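\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{fullpage}
\usepackage[bookmarks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\W}{\mathcal{W}}

\title{Minimum number of monotone subsequences in permutations: an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balogh, Hu, Lidick\'y, Pikhurko, Udvari and Volec determined, for large $n$, the least number of monotone subsequences of length four in a permutation of $[n]$, and the permutations that attain it. Their proof rests on a flag algebra computation. We give a short proof by counting, without a computer. It works for subsequences of any length $k+1$ and yields the exact minimum for every $n$, as conjectured by Myers. For $k\ge3$ and large $n$, it also shows that in an extremal permutation all monotone subsequences of length $k+1$ have the same direction.
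\end{abstract}

\section{Introduction}

Erd\H{o}s and Szekeres~\cite{ES} proved that a permutation of $[n]=\{1,\dots,n\}$ has a monotone subsequence of length $k+1$ as soon as $n>k^2$. How many such subsequences must it have? This question was studied by Myers~\cite{Myers}, who attributes it to Albert, Atkinson and Holton. We write $m_k(\tau)$ for the number of monotone subsequences of length $k+1$ in a permutation $\tau$.

Cut $[n]$ into $k$ intervals of sizes as equal as possible. List the intervals from the highest to the lowest, each in increasing order, and call the resulting permutation $\tau_k(n)$. Each of its monotone subsequences of length $k+1$ stays within one interval, so $m_k(\tau_k(n))$ equals
\[
\mu_k(n):=\sum_{i=0}^{k-1}\binom{\floor{(n+i)/k}}{k+1}.
\]

\begin{conjecture}[Myers~\cite{Myers}]\label{con:myers}
For all positive integers $n$ and $k$, every permutation $\tau$ of $[n]$ satisfies $m_k(\tau)\ge\mu_k(n)$.
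\end{conjecture}

Myers settled the case $k=2$ with the help of Goodman's formula~\cite{Goodman}. Samotij and Sudakov~\cite{SS} proved the conjecture for large $k$ and $n\le k^2+ck^{3/2}/\log k$, where $c>0$ is a constant. Bastos and Coregliano~\cite{BC} proved its asymptotic form for layered permutations.

Let $\W_n^k$ be the set of permutations $\tau$ of $[n]$ such that $m_k(\tau)=\mu_k(n)$ and all monotone subsequences of length $k+1$ in $\tau$ have the same direction. Myers~\cite{Myers} listed the members of $\W_n^k$ for $k\ge3$ and $n\ge k(2k-1)$. Their number is $2\binom{k}{n\bmod k}C_k^{2k-2}$, where $C_k=\frac1{k+1}\binom{2k}{k}$. The work closest to ours is the following theorem.

\begin{thm}[Balogh, Hu, Lidick\'y, Pikhurko, Udvari and Volec~\cite{BHLPUV}]\label{thm:four}
If $n$ is large enough, then every permutation $\tau$ of $[n]$ satisfies
\[
m_3(\tau)\ge\binom{\floor{n/3}}4+\binom{\floor{(n+1)/3}}4+\binom{\floor{(n+2)/3}}4,
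\]
and equality holds precisely for $\tau\in\W_n^3$.
\end{thm}

The proof in~\cite{BHLPUV}, which is the only earlier one we know of, uses Razborov's flag algebras~\cite{Razborov}. A semidefinite program over the $776$ permutation graphs on seven vertices is solved by computer and rounded to a rational certificate, with matrices of order up to $71$. The list of graphs on which the certificate is tight is then combined with the infinite removal lemma~\cite{AS} and a stability argument. The same paper announces asymptotic results for $k=4$ and $k=5$, also by flag algebras.

We replace the computation by an induction on $k$, which proves all of Conjecture~\ref{con:myers}.

\begin{thm}\label{thm:bound}
For all positive integers $n$ and $k$, every permutation $\tau$ of $[n]$ satisfies $m_k(\tau)\ge\mu_k(n)$.
\end{thm}

Tracing the case of equality leads to the extremal permutations.

\begin{thm}\label{thm:exact}
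For every $k\ge3$ there is $n_0$ such that a permutation $\tau$ of $[n]$ with $n\ge n_0$ satisfies $m_k(\tau)=\mu_k(n)$ if and only if $\tau\in\W_n^k$.
\end{thm}

Theorem~\ref{thm:four} is the case $k=3$ of Theorems~\ref{thm:bound} and~\ref{thm:exact}. Our proofs use none of the results quoted above.

The idea is to describe a monotone subsequence by its first term and a list of instructions of the form ``move to the $s$-th later term that is larger'' (or smaller). An injection, in the spirit of Seidenberg's proof~\cite{Seidenberg} of the Erd\H{o}s--Szekeres theorem, shows that few lists with a small sum are impossible to follow. We combine this with the induction hypothesis, applied to the terms that are preceded by many smaller terms and by many larger ones.

Section~\ref{sec:points} restates the theorems for sets of points in the plane. Section~\ref{sec:walks} contains the whole proof of Theorem~\ref{thm:bound} and records what equality implies. In Section~\ref{sec:stability} we deduce that one of the two directions is rare in an extremal permutation, and in Section~\ref{sec:exact} that it does not occur at all. That last step follows the outline of~\cite[Section~5]{BHLPUV}.

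\section{Point Configurations}\label{sec:points}

A \emph{configuration} is a finite set $P$ of points in the plane, no two on a horizontal or a vertical line. A permutation $\tau$ gives the configuration of points $(i,\tau(i))$. An \emph{$m$-chain} is a set of $m$ points that rises from left to right, and an \emph{$m$-antichain} is one that falls. Such a set \emph{starts} at its leftmost point. Let $F_k(P)$ be the total number of $(k+1)$-chains and $(k+1)$-antichains in $P$. Theorem~\ref{thm:bound} takes the following form.

\begin{thm}\label{thm:boundP}
Every configuration $P$ of $n$ points satisfies $F_k(P)\ge\mu_k(n)$ for all $k\ge1$.
\end{thm}

With $k$ understood, we call $P$ \emph{extremal} if $F_k(P)=\mu_k(|P|)$.

\begin{thm}\label{thm:exactP}
For $k\ge3$, every sufficiently large extremal configuration is a union of $k$ chains or a union of $k$ antichains.
\end{thm}

\noindent\textbf{Remark:} A union of $k$ antichains has no $(k+1)$-chain, and a union of $k$ chains has no $(k+1)$-antichain. So Theorem~\ref{thm:exactP} gives the ``only if'' part of Theorem~\ref{thm:exact}. The ``if'' part holds by the definition of $\W_n^k$.
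\medskip

For $x\in P$, let $\NE(x)$, $\NW(x)$, $\SE(x)$ and $\SW(x)$ be the sets of points of $P$ in the four open quadrants at $x$. Put
\[
a(x)=|\SW(x)|,\qquad b(x)=|\NW(x)|,\qquad p(x)=a(x)+b(x).
\]
Thus $p(x)$ is the number of points to the left of $x$. For $g\ge1$, let
\[
S_g=\{x\in P: a(x)\ge g\text{ and }b(x)\ge g\}.
\]
\emph{Reflection} always means reflection in a horizontal line. It swaps chains with antichains and $a$ with $b$, and it preserves each $S_g$.

For $j\ge1$ we set $\binom mj=0$ for all integers $m<j$, including the negative ones. Then $\binom mj$ counts the $j$-tuples of positive integers with sum at most $m$. It is a convex function of $m\in\mathbb Z$, and it equals $\binom{m+1}{j+1}-\binom m{j+1}$, so its sums over consecutive values of $m$ telescope. In particular, for $t\ge0$,
\begin{equation}\label{eq:deficit}
\sum_{i=0}^{kt-1}\left[\binom tk-\binom{\floor{i/k}}k\right]
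=k\left[t\binom tk-\binom t{k+1}\right]=k^2\binom{t+1}{k+1}.
\end{equation}
The definition of $\mu_k$ gives $\mu_k(i+1)-\mu_k(i)=\binom{\floor{i/k}}k$. Hence, with $t=\floor{n/k}$,
\begin{equation}\label{eq:mu}
\mu_k(n)=\sum_{i=0}^{n-1}\binom{\floor{i/k}}k=n\binom tk-k^2\binom{t+1}{k+1}.
\end{equation}

\section{Counting Walks}\label{sec:walks}

From now on $P$ is a configuration of $n$ points, and
\[
k\ge2,\qquad j=k-1,\qquad t=\floor{n/k}.
\]
Let $u(x)$ and $v(x)$ be the numbers of $k$-chains and of $k$-antichains that start at $x$. Sorting the $(k+1)$-chains and $(k+1)$-antichains by their second point gives
\begin{equation}\label{eq:second}
F_k(P)=\sum_{x\in P}\bigl(a(x)u(x)+b(x)v(x)\bigr).
\end{equation}

An \emph{ascending walk} is specified by a point $x_0\in P$ and a tuple $s=(s_1,\dots,s_j)$ of positive integers. Its \emph{cost} is $|s|=s_1+\dots+s_j$. In step $r$ it moves from $x_{r-1}$ to the $s_r$-th point from the left in $\NE(x_{r-1})$, which we call $x_r$. The walk \emph{fails} if at some step there is no such point, and it \emph{succeeds} otherwise. The successful ascending walks from $x$ are in bijection with the $k$-chains starting at $x$, so we may speak of the cost of a $k$-chain. \emph{Descending walks} are defined in the same way, with $\SE$ in place of $\NE$.

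Let $\phi(x,m)$ and $\psi(x,m)$ be the numbers of failing ascending and of failing descending walks from $x$ of cost at most $m$. For every integer $m$,
\begin{equation}\label{eq:trivial}
u(x)+\phi(x,m)\ge\binom mj\qquad\text{and}\qquad v(x)+\psi(x,m)\ge\binom mj.
\end{equation}
In each case equality means that all successful walks of that kind from $x$ have cost at most~$m$. Our first lemma says that few walks fail.

\begin{lem}\label{lem:fail}
For every integer $T$,
\[
\sum_{x\in P}\phi(x,T-b(x))\le j\binom{T+1}k\qquad\text{and}\qquad
\sum_{x\in P}\psi(x,T-a(x))\le j\binom{T+1}k.
\]
\end{lem}

\begin{proof}
By reflection it is enough to prove the first inequality. Fix $i\in\{0,\dots,j-1\}$. Consider an ascending walk with $b(x_0)+|s|\le T$ that reaches $x_i$ and then fails, so that $c:=|\NE(x_i)|<s_{i+1}$. For $1\le r\le i$, let $x_{r-1}$ be the $s'_r$-th point from the top in $\SW(x_r)$.

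Count the points that lie above $x_{r-1}$ and to the left of $x_r$. Splitting them by the vertical line through $x_{r-1}$ gives $b(x_{r-1})+s_r-1$. Splitting them by the horizontal line through $x_r$ gives $b(x_r)+s'_r-1$. So $b(x_{r-1})+s_r=b(x_r)+s'_r$, and therefore
\[
\bigl(s'_1,\dots,s'_i,\ \ b(x_i)+c+1,\ \ s_{i+1}-c,\ \ s_{i+2},\dots,s_j\bigr)
\]
is a $k$-tuple of positive integers with sum $b(x_0)+|s|+1\le T+1$.

This tuple determines the walk. Indeed, $x_i$ is the $(b(x_i)+c+1)$-th point from the top in $P$. From $x_i$ we recover $c$, and hence $s_{i+1}$. From $x_i$ and $s'_i,\dots,s'_1$ we recover $x_{i-1},\dots,x_0$, and hence $s_1,\dots,s_i$. So each of the $j$ values of $i$ accounts for at most $\binom{T+1}k$ walks.
\end{proof}

The second lemma lets us count the walks from a point of $S_g$ together with the chains and antichains inside $S_g$. For $x\in S_g$, let $f_g(x)$ be the number of $k$-chains and $k$-antichains in $S_g$ that start at $x$. Let $w_g(x)$ be the number of points of $P\setminus S_g$ to the right of $x$.

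\begin{lem}\label{lem:share}
For every $x\in S_g$ and every integer $m$,
\[
u(x)+\phi(x,m)+v(x)+\psi(x,m)\ge\binom mj+f_g(x)-\binom{m-w_g(x)}j.
\]
\end{lem}

\begin{proof}
Let $W=\NE(x)\setminus S_g$. Every $z\in W$ has $a(z)>a(x)\ge g$, and so $b(z)<g$. All points $y\in\NW(z)$ then have $b(y)<g$ as well. Thus
\begin{equation}\label{eq:above}
\text{each point of $W$ lies above all points of $S_g$ to its left.}
\end{equation}
Among the $k$-chains starting at $x$, let $u'$ be the number contained in $S_g$, and let $u''=\binom mj-\phi(x,m)$ be the number of cost at most $m$. We show that
\begin{equation}\label{eq:overlap}
u'+u''-u(x)\le\binom{m-|W|}j.
\end{equation}

Group the $k$-chains $x=x_0,x_1,\dots,x_j$ by their initial part $x_0,\dots,x_{j-1}$. A group whose initial part is not contained in $S_g$ adds nothing to $u'$, so it contributes at most $0$ to the left side of~\eqref{eq:overlap}.

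Now take an initial part contained in $S_g$. It is determined by $\sigma=(\sigma_1,\dots,\sigma_{j-1})$, where $x_r$ is the $\sigma_r$-th point from the left in $\NE(x_{r-1})\cap S_g$. Suppose that $q$ points of $W$ lie to the left of $x_{j-1}$. By~\eqref{eq:above}, a point of $W$ that lies horizontally between $x_{r-1}$ and $x_r$ belongs to $\NE(x_{r-1})$. So the first $j-1$ steps cost $|\sigma|+q$, and the group adds at most $\max\{m-|\sigma|-q,0\}$ to $u''$. By~\eqref{eq:above} again, the other $|W|-q$ points of $W$ belong to $\NE(x_{j-1})$, so the group adds $|W|-q$ to $u(x)-u'$. Its contribution to~\eqref{eq:overlap} is therefore at most $\max\{m-|W|-|\sigma|,0\}$. This is the number of ways to extend $\sigma$ to a $j$-tuple of positive integers with sum at most $m-|W|$. Summing over $\sigma$ proves~\eqref{eq:overlap}.

By reflection, the analogue of~\eqref{eq:overlap} holds for antichains, with $W'=\SE(x)\setminus S_g$ in place of $W$. Adding the two inequalities, we get
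\[
u(x)+\phi(x,m)+v(x)+\psi(x,m)\ge f_g(x)+2\binom mj-\binom{m-|W|}j-\binom{m-|W'|}j.
\]
Finally, $|W|+|W'|=w_g(x)$, so $\binom{m-|W|}j+\binom{m-|W'|}j\le\binom mj+\binom{m-w_g(x)}j$ by convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundP}]
We use induction on $k$. The base case is $F_1(P)=\binom n2=\mu_1(n)$. Let $k\ge2$, put $\lambda_g(x)=t+g-1-p(x)$, and consider
\[
\Sigma=\sum_{x\in P}\left[\sum_{g=1}^{a(x)}\bigl(u(x)+\phi(x,\lambda_g(x))\bigr)
+\sum_{g=1}^{b(x)}\bigl(v(x)+\psi(x,\lambda_g(x))\bigr)\right].
\]

We first bound $\Sigma$ from above. The substitution $h=a(x)+1-g$ turns $\lambda_g(x)$ into $t-h-b(x)$. By Lemma~\ref{lem:fail}, the terms with $\phi$ add up to
\begin{equation}\label{eq:failures}
\sum_{h\ge1}\ \sum_{x:\,a(x)\ge h}\phi(x,t-h-b(x))
\le\sum_{h\ge1}\sum_{x\in P}\phi(x,t-h-b(x))
\le j\binom{t+1}{k+1}.
\end{equation}
The same bound holds for the terms with $\psi$. Hence, by~\eqref{eq:second},
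\begin{equation}\label{eq:upper}
\Sigma\le F_k(P)+2j\binom{t+1}{k+1}.
\end{equation}

To bound $\Sigma$ from below, write $\ell(x)=\min\{a(x),b(x)\}$. If $g\le\ell(x)$, then $x\in S_g$ and $g$ occurs in both inner sums; here we apply Lemma~\ref{lem:share}. If $\ell(x)<g\le p(x)-\ell(x)$, then $g$ occurs in just one of them, and we apply~\eqref{eq:trivial}. Either way we obtain a term $\binom{\lambda_g(x)}j$, and these terms telescope. The result is
\begin{equation}\label{eq:lower}
\Sigma\ge\sum_{x\in P}\left[\binom{t-\ell(x)}k-\binom{t-p(x)}k\right]+\sum_{g\ge1}D_g,
\end{equation}
where
\[
D_g=\sum_{x\in S_g}\left[f_g(x)-\binom{\lambda_g(x)-w_g(x)}j\right].
\]

\begin{claim}\label{cl:D}
For every $g\ge1$,
\[
D_g\ge|S_g|\binom{t-g}j-j^2\binom{t-g+1}k.
\]
The inequality is strict if $k\ge3$, $g\le t-j$ and $|S_g|>j(t-g+1)$.
\end{claim}

\begin{proof}
Put $T=t-g$. For $0\le i<|S_g|$, let $x$ be the point of $S_g$ with exactly $i$ points of $S_g$ to its right, and let $e_i=\lambda_g(x)-w_g(x)$. Since $p(x)\ge2g$, we have $e_i<T$. If $T<0$, all the binomial coefficients vanish and the claim is clear. So assume $T\ge0$. The sum of $f_g$ over $S_g$ is $F_j(S_g)$, so the induction hypothesis and~\eqref{eq:mu} give
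\begin{equation}\label{eq:induction}
D_g\ge\sum_{i=0}^{|S_g|-1}\left[\binom{\floor{i/j}}j-\binom{e_i}j\right].
\end{equation}

From $w_g(x)=n-1-p(x)-i$ and $n\ge(j+1)t$ we get
\[
i=e_i+n-t-g\ge e_i+jT+(j-1)g\ge jT+e_i+j-1.
\]
Thus $q:=\floor{i/j}-T$ is at least $e_i/j$. If $\binom{e_i}j\ne0$, then $q\ge1$ and
\begin{equation}\label{eq:absorb}
\binom{e_i}j=\frac{e_i}j\binom{e_i-1}{j-1}\le q\binom T{j-1}\le\binom{T+q}j-\binom Tj.
\end{equation}
So the $i$-th term of~\eqref{eq:induction} equals $\binom{\floor{i/j}}j$ when $i<jT$, and it is at least $\binom Tj$ when $i\ge jT$. By~\eqref{eq:deficit}, with $j$ and $T$ in place of $k$ and $t$, the terms with $i<jT$ fall short of $\binom Tj$ by at most $j^2\binom{T+1}k$ in total. This proves the inequality.

Under the extra assumptions, $T\ge j\ge2$ and some term has $q\ge1$. That term exceeds $\binom Tj$. This is clear if $\binom{e_i}j=0$, and otherwise the first inequality in~\eqref{eq:absorb} is strict.
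\end{proof}

A point $x$ lies in $S_g$ exactly for $g\le\ell(x)$. So summing Claim~\ref{cl:D} over $g$ gives
\[
\sum_{g\ge1}D_g\ge\sum_{x\in P}\left[\binom tk-\binom{t-\ell(x)}k\right]-j^2\binom{t+1}{k+1}.
\]
Also $\sum_x\binom{t-p(x)}k=\binom{t+1}{k+1}$, because $p$ takes each of the values $0,\dots,n-1$ once. We substitute both facts into~\eqref{eq:lower} and compare with~\eqref{eq:upper}. Since $1+2j+j^2=k^2$, we obtain from~\eqref{eq:mu} that
\[
F_k(P)\ge n\binom tk-(1+2j+j^2)\binom{t+1}{k+1}=\mu_k(n).\qedhere
\]
\end{proof}

For an extremal configuration, all the estimates that were added up in this proof are equalities. We need three consequences.

\begin{prop}\label{prop:tight}
Let $k\ge3$ and let $P$ be extremal.
\begin{enumerate}[(i)]
\item Every ascending or descending walk from a point $x$ of cost at most $t-1-p(x)$ succeeds.
\item If $a(x)>b(x)$, every successful ascending walk from $x$ has cost at most $t-a(x)$. If $b(x)>a(x)$, every successful descending walk from $x$ has cost at most $t-b(x)$.
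\item $|S_g|\le j(t-g+1)$ for $1\le g\le t-j$.
\end{enumerate}
\end{prop}

\begin{proof}
By reflection we need only consider ascending walks. Equality in the first step of~\eqref{eq:failures} forces the term with $h=a(x)+1$ to vanish, which is~(i). If $a(x)>b(x)$, then for $g=b(x)+1$ we applied~\eqref{eq:trivial} with $m=t-a(x)$, and equality there is~(ii). Equality in Claim~\ref{cl:D} gives~(iii).
\end{proof}

\section{Stability Property}\label{sec:stability}

In this section and the next, $k\ge3$ is fixed and $n$ is large. Implied constants may depend on~$k$.

\begin{thm}\label{thm:stability}
Up to reflection, an extremal configuration of $n$ points has only $O(n^k)$ chains with $k+1$ points.
\end{thm}

\begin{proof}
Reflect $P$, if necessary, so that its second point from the left, $z_1$, lies below the first. We will find a nearly decreasing set of $t-O(1)$ points in the lower left corner of $P$.

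We have $a(z_1)=0$ and $b(z_1)=1$. By Proposition~\ref{prop:tight}(i) and~(ii), a descending walk from $z_1$ succeeds if its cost is at most $t-2$, and fails if its cost is at least $t$. Call a point $x$ \emph{minimal} if $a(x)=0$. If $x$ is minimal, then $\SE(x)$ consists of all points below $x$, and its leftmost point is minimal too. So the point $z$ reached from $z_1$ by $j-2$ descending steps of size $1$ is minimal.

Let $y_1,y_2,\dots$ be the points below $z$, from left to right, and put $m=t-j$. For $1\le i<m$, the descending walks from $z_1$ given by $(1,\dots,1,i,m-i)$ and $(1,\dots,1,i,m-i+2)$ have costs $t-2$ and $t$. Hence $y_i$ exists and
\begin{equation}\label{eq:SE}
m-i\le|\SE(y_i)|\le m-i+1.
\end{equation}
Let $L=\{y_1,\dots,y_{m-1}\}$. Suppose that $y_i\in L$ and that $\NE(y_i)$ contains $q\ge1$ points of $L$, the last of which is $y_r$. A point of $\SE(y_i)$ either lies in $\SE(y_r)$ or is one of the $r-i-q$ points among $y_{i+1},\dots,y_r$ that are below $y_i$. By~\eqref{eq:SE}, $m-i\le(m-r+1)+(r-i-q)$, so $q\le1$. Thus
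\begin{equation}\label{eq:one}
|\NE(y)\cap L|\le1\qquad\text{for every }y\in L.
\end{equation}
Since $\SW(y)\subseteq L$ for $y\in L$, it follows that $\sum_{y\in L}a(y)\le|L|$.

Next we locate $L$. The point $y_1$ is minimal, and by~\eqref{eq:SE} at most $m<t$ points lie below it. By~\eqref{eq:one}, all but at most one of the points of $L$ are therefore among the $t$ lowest points of $P$. If a minimal point of $L$ were followed in $L$ by two non-minimal ones, it would lie below both, contrary to~\eqref{eq:one}. So the last $2k$ points of $L$ include $k$ minimal points, and these form an antichain. Its starting point $y$ has $b(y)>0=a(y)$, so $p(y)=b(y)<t$ by Proposition~\ref{prop:tight}(ii). Hence all but at most $2k$ of the points of $L$ are among the $t$ leftmost points of $P$.

Let $L'$ consist of the points of $L$ that are both among the $t$ lowest and among the $t$ leftmost points of $P$. Let $Q$ consist of the points of $P$ that are among neither. Then $|L'|\ge t-4k$, so at most $8k$ points lie outside $L'\cup Q$. Every $x\in Q$ has $L'\subseteq\SW(x)$, and thus $a(x)\ge t-4k$. If $b(x)\ge a(x)$, then $x$ lies in $S_{t-4k}$, which has $O(1)$ points by Proposition~\ref{prop:tight}(iii). If $b(x)<a(x)$, then $u(x)\le\binom{4k}j$ by Proposition~\ref{prop:tight}(ii).

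The number of $(k+1)$-chains is $\sum_xa(x)u(x)$, and always $a(x)\le n$ and $u(x)\le n^{k-1}$. The points of $L'$ contribute at most $|L|n^{k-1}$ to this sum. The points of $Q$ with $b(x)<a(x)$ contribute $O(n^2)$, and the remaining $O(1)$ points contribute $O(n^k)$.
\end{proof}

\section{Exact Result}\label{sec:exact}

We begin with a threshold version of Mirsky's partition into antichains~\cite{Mirsky}. The later steps adapt those taken for $k=3$ in~\cite[Section~5]{BHLPUV}: bound the count through one point, note that no point splits three parts, and weigh the gain from a bad pair against its cost.

\begin{proof}[Proof of Theorem~\ref{thm:exactP}]
Consider any sequence of extremal configurations $P$ with $n\to\infty$. By Theorem~\ref{thm:stability}, we may assume that each has $O(n^k)$ chains with $k+1$ points. We show that $P$ is eventually a union of $k$ antichains. Two points are \emph{comparable} if they form a chain, and \emph{incomparable} if they form an antichain.

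Let $\theta=n^{1-1/(2k)}$, $P_0=P$ and $P_i=\{x\in P_{i-1}:|\SW(x)\cap P_{i-1}|\ge\theta\}$. Each point of $P_k$ is the last point of at least $\theta^k$ chains with $k+1$ points, so $|P_k|=O(\sqrt n)$. Partition $P$ into the parts $V_i=P_{i-1}\setminus P_i$ for $1\le i<k$, and $V_k=P_{k-1}$. Call a pair of points \emph{bad} if they are comparable and lie in the same part, and \emph{missing} if they are incomparable and lie in different parts. There are at most $\theta n+|P_k|n=o(n^2)$ bad pairs.

The parts therefore contain $\sum_i\binom{|V_i|}{k+1}-o(n^{k+1})$ antichains with $k+1$ points, while $F_k(P)=(k+o(1))\binom t{k+1}$. By the strict convexity of $\xi\mapsto\xi^{k+1}$ on $[0,1]$, every part has $t+o(n)$ points, and only $o(n^{k+1})$ of the $(k+1)$-antichains meet more than one part.

Let $\alpha_i(x)$ be the proportion of the points of $V_i$ that are incomparable with $x$. The number of antichains formed by $x$ and $k$ other points of $V_i$ is $(\alpha_i(x)^k+o(1))\binom tk$, uniformly in $x$. Hence $\sum_{x\notin V_i}\alpha_i(x)^k=o(n)$. By H\"older's inequality $\sum_{x\notin V_i}\alpha_i(x)=o(n)$, so there are $o(n^2)$ missing pairs.

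\begin{lem}\label{lem:unit}
Uniformly in $x\in P$, the vector $(\alpha_1(x),\dots,\alpha_k(x))$ is within $o(1)$ of a standard basis vector.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, we can choose points $x$ whose vectors tend to a limit $(\alpha_1,\dots,\alpha_k)$ that is not a standard basis vector.

By Theorem~\ref{thm:boundP} applied to $P\setminus\{x\}$, the number of $(k+1)$-chains and $(k+1)$-antichains through $x$ is at most $\mu_k(n)-\mu_k(n-1)\le\binom tk$. If we pick from each part a point comparable with $x$, then these points form a chain with $x$ unless they include a missing pair. This gives $(\prod_i(1-\alpha_i)+o(1))t^k$ chains. Adding the antichains counted above, we find that
\begin{equation}\label{eq:degree}
\sum_{i=1}^k\alpha_i^k+k!\prod_{i=1}^k(1-\alpha_i)\le1.
\end{equation}
In particular no $\alpha_i$ equals $1$, since all the others would then vanish.

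Suppose that three of the $\alpha_i$ are positive. In each of the three corresponding parts, pick one point comparable with $x$ and one incomparable with $x$. There are $\Omega(n^6)$ choices, so some choice contains no bad or missing pair. It consists of three $2$-antichains, and points from different ones are comparable. These three pairs can thus be ordered so that each lies entirely above and to the right of the previous one. The horizontal line through $x$ separates at most one pair, and so does the vertical line. Hence some pair lies in a single quadrant at $x$, contrary to its choice.

We may now assume that $1>\alpha_1\ge\alpha_2$ and $\alpha_3=\dots=\alpha_k=0$. To contradict~\eqref{eq:degree}, we check that
\begin{equation}\label{eq:two}
\alpha_1^k+\alpha_2^k+k!\,(1-\alpha_1)(1-\alpha_2)>1.
\end{equation}
If $\alpha_2\le1/2$, then, as $k!\ge2k$, the left side is at least $\alpha_1^k+k(1-\alpha_1)>1$. If $\alpha_2>1/2$, take disjoint subintervals of $[0,1]$ of lengths $1-\alpha_1$ and $1-\alpha_2$. A sample of $k$ independent uniform points misses the first with probability $\alpha_1^k$, misses the second with probability $\alpha_2^k$, and meets both with probability at most $k(k-1)(1-\alpha_1)(1-\alpha_2)$. One of these events always occurs, and the first two occur together with positive probability. This gives~\eqref{eq:two}.
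\end{proof}

Simultaneously move every point $x$ to the part $V_i$ for which $\alpha_i(x)=1-o(1)$. A point that changes its part was in $\Omega(n)$ missing pairs, so only $o(n)$ points do. In the new partition each part still has $t+o(n)$ points, and by Lemma~\ref{lem:unit} every point is in $o(n)$ missing pairs.

Let $B$ be the number of bad pairs in the new partition. Adding one point from each other part extends a bad pair to a $(k+1)$-chain in $(1+o(1))t^{k-1}$ ways, and such a chain contains no other bad pair. On the other hand, a bad pair lies in $(1+o(1))t^{k-1}/(k-1)!$ of the $(k+1)$-subsets of its own part, and a subset of a part with no bad pair is an antichain. Therefore
\[
\mu_k(n)=F_k(P)\ge\sum_{i=1}^k\binom{|V_i|}{k+1}+\left(1-\frac1{(k-1)!}-o(1)\right)Bt^{k-1}.
\]
The sum is at least $\mu_k(n)$ by convexity, and $(k-1)!\ge2$. So $B=0$ for large $n$, and every part is an antichain.
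\end{proof}

\section{Conclusion}

Theorem~\ref{thm:bound} establishes Conjecture~\ref{con:myers} for all $n$ and $k$, and Theorem~\ref{thm:exact} identifies the extremal permutations for $k\ge3$ and large $n$. The latter theorem does need a lower bound on $n$: for $n=k^2+k+1$ there are extremal permutations with monotone subsequences of length $k+1$ in both directions~\cite{SS}. Myers~\cite{Myers} conjectured that $n\ge k(2k-1)$ is enough, apart from the case $k=3$, $n=16$. We have not estimated $n_0$, and we leave this question open.

\end{document}
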